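# The Law of Motion in a Model for Quantum Friction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A classical particle in the medium of Bruneau and De Bièvre feels a drag force proportional to a power of its speed. We determine the long-time motion of the quantum particle in this medium. Let $d$ be the dimension, let $\mu>-1/2$ be the infrared exponent of the coupling, and put $\gamma=d+4+4\mu$. For non-vanishing form factors, every non-zero coupling constant and every initial state, we prove that $q(t)/t^{1-1/\gamma}$ converges in law. The limit is explicit, has no atoms and does not depend on the state. The mean velocity therefore decays exactly like $t^{-1/\gamma}$, and the particle never stops. The proof shows that at small momenta a linear Boltzmann equation describes the motion uniformly in time, with no weak coupling limit.

## 1. Introduction

The velocity of a body subject to a drag force of power type obeys
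$$\dot v=-c\,|v|^{s-1}v. \tag{1.1}$$
For $s>1$ the speed decays like $t^{-1/(s-1)}$, and for $s<2$ the body travels only a finite distance. Bruneau and De Bièvre [6] introduced a Hamiltonian system that produces such a force. A particle in $\mathbb R^d$ moves through independent three-dimensional wave fields, one at each point of space. The exponent is $s=2+2\mu$, where $\mu$ measures the coupling to low frequencies.

De Bièvre, Faupin and Schubnel [7] studied the quantized model at small coupling. They proved that the Hamiltonian at total momentum zero has a ground state if $\mu>-1/2$. For $\mu>1/2$ they proved that the spectrum at non-zero momentum is absolutely continuous. Duerinckx and Shirley [11] improved these spectral results and described the unperturbed mass shell as a resonance, also at weak coupling. The question behind this work, raised in [7], is dynamical: how does the quantum particle slow down, and how does its motion compare with the classical one?

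We answer this question for all $\mu>-1/2$ and all non-zero couplings. The answer is not (1.1). For every initial state,
$$\frac{q(t)}{t^{1-1/\gamma}}\ \longrightarrow\ \mathrm{const}\cdot X_*\quad\text{in law},\qquad \gamma=d+2s, \tag{1.2}$$
where $X_*$ is the time integral of a self-similar jump process. The velocity tends to zero, but the particle escapes to infinity faster than diffusively. This is so even for $-1/2<\mu<0$, where (1.1) predicts that it stops.

The linear Boltzmann equation for a particle coupled to a Bose field was derived by Erdős [12] for coupling $g\to0$ and times of order $g^{-2}$. De Roeck and Fröhlich [8] and De Roeck and Kupiainen [9] proved diffusion at fixed small coupling for a heavy lattice particle at positive temperature. The present situation is different. There is no small parameter, the temperature is zero, and the time between collisions diverges. Kim and Huse [16] obtained a superdiffusive law of the type (1.2) for an impurity in a Fermi sea, starting from a Boltzmann equation. We are not aware of an earlier derivation of such a law from the Schrödinger equation. For rates of slowing down in a classical Hamiltonian model, see [13].

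Section 2 introduces the jump process. Section 3 contains the model and the main result, Theorem 3.1. Its three parts are proved in Sections 4, 5 and 6. Two appendices contain auxiliary facts.

## 2. The classical law and the kinetic process

We begin with the heuristic picture. A classical particle with velocity $v$ excites a mode with frequency $\omega$ and momentum $\xi$ when $\omega=v\cdot\xi$. The coupling to such a mode is of order $\omega^s$, and all $|\xi|\lesssim1$ take part. This leads to (1.1).

A quantum particle with energy $DP^2$ and velocity $v=2DP$ recoils, and the condition becomes $\omega=v\cdot\xi-D\xi^2$. Only $|\xi|\le2|P|$ can contribute, and each emission changes the momentum by a finite fraction. The golden rule suggests the jump rates
$$r(P,P')=c_0\,(P^2-P'^2)_+^{\,s},\qquad \bar r(P)=\int r(P,P')\,dP'=\mathrm{const}\cdot|P|^{\gamma}. \tag{2.1}$$

Let $\mathsf P_t$ be the Markov jump process with these rates, and put $X_t=2D\int_0^t\mathsf P_u\,du$. We write $\mathbf E_P$ for the expectation when $\mathsf P_0=P$. The successive values of the process satisfy $\mathsf p_{j+1}=|\mathsf p_j|\zeta_{j+1}$, where the $\zeta_j$ are independent with density proportional to $(1-\zeta^2)_+^s$. Thus $-\log|\mathsf p_j|$ is a renewal process whose gaps have a density and a finite mean.

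The process can be started from infinity, as is familiar for self-similar Markov processes [3]. Take $c_0=1$. Let $(-\log|\mathsf p_j|)_{j\in\mathbb Z}$ be the stationary version of the renewal process. Choose independent uniform directions, and exponential holding times with rates $\bar r(\mathsf p_j)$. The holding times with $j\le0$ have a finite sum, so they can all be laid end to end starting from time $0$. This defines a process $(\mathsf P^*_u)_{u>0}$. We set
$$X_*=\int_0^1\mathsf P_u^*\,du .$$
Its law depends only on $d$ and $s$.

**Lemma 2.1.** *For every starting point $P\ne0$, $t^{1/\gamma-1}X_t$ converges in law to $2Dc_0^{-1/\gamma}X_*$. The law of $X_*$ is rotation invariant and has no atoms.*

*Proof.* Rescaling reduces the claim to $c_0=2D=1$. The process $u\mapsto t^{1/\gamma}\mathsf P_{tu}$ is the same process started at $t^{1/\gamma}P$. So we must show that $X_1\to X_*$ in law as $|P|\to\infty$.

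Let $\tau$ be the first time at which $|\mathsf P|<M$. The expected number of $\mathsf p_j$ in any dyadic shell is bounded. Hence $\mathbf E\tau\le CM^{-\gamma}$ and $\mathbf E\int_0^\tau|\mathsf P_u|du\le CM^{1-\gamma}$. It follows that
$$\mathbf E\Big|X_1-\int_\tau^{\tau+1}\mathsf P_u\,du\Big|\le CM^{1-\gamma},$$
uniformly in $P$, and the same holds for $\mathsf P^*$. By the renewal theorem [1], the law of $\mathsf P_\tau$ converges in total variation to the corresponding law for $\mathsf P^*$. Let $|P|\to\infty$ and then $M\to\infty$.

Given the moduli and the holding times, $X_*$ is a sum of infinitely many independent, rotation invariant, non-zero vectors. Such a sum has no atoms, by the Littlewood–Offord inequality. ∎

## 3. The quantum model

### 3.1. The total Hamiltonian

Let $\rho_1\in\mathcal S(\mathbb R^d)$ and $\rho_2\in\mathcal S(\mathbb R^3)$ be real and radial. In [7] the bosons have variables $(k,\xi)\in\mathbb R^{3+d}$, energy $|k|$, and coupling function $g\,e^{-i\xi\cdot q}|k|^\mu\hat\rho_1(\xi)\hat\rho_2(k)$. The modes orthogonal to the radial functions of $k$ form a free field with no influence on the particle, so we discard them.

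Write $z=(\omega,\xi)$ with $\omega=|k|$. Let $\mathcal F$ be the Fock space over $\mathfrak h=L^2(\mathbb R_+\times\mathbb R^d,dz)$, with vacuum $\Omega$ and number operator $N$. Put $H_f=d\Gamma(\omega)$ and $P_f=d\Gamma(\xi)$. On $\mathcal H=L^2(\mathbb R^d)\otimes\mathcal F$ the Hamiltonian is
$$H=-\Delta_q+H_f+a^*(e^{-i\xi\cdot q}h)+a(e^{-i\xi\cdot q}h),$$
$$h(z)=\sigma(\omega)\hat\rho_1(\xi),\qquad \sigma(\omega)=\sqrt{4\pi}\,g\,\omega^{1+\mu}\hat\rho_2(\omega).$$
We assume $\mu>-1/2$ and use the notation
$$s=2+2\mu>1,\qquad \kappa=s+\tfrac d2>\tfrac32,\qquad\gamma=2\kappa,\qquad J=\sigma^2 .$$
Then $h/\omega\in\mathfrak h$, and $J(\omega)=J_0\,\omega^s(1+O(\omega^2))$ with $J_0=4\pi g^2\hat\rho_2(0)^2$.

### 3.2. Translation invariance and fiber decomposition

As in [7], $H$ is the direct integral over the total momentum $P$ of
$$H(P)=p^2+H_f+a^*(h)+a(h),\qquad p=P-P_f,$$
acting in $\mathcal F$. The operator $e^{-i\xi\cdot q}$ maps the fiber $P$ to the fiber $P-\xi$ and acts as the identity of $\mathcal F$.

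Put $E_g=\inf\operatorname{spec}H(0)$, $K(P)=H(P)-E_g$ and $K=H-E_g$. The operators $K(P)$ have a common domain and are norm resolvent continuous in $P$. Uniformly in $P$, $p^2+H_f\le C(K(P)+1)$. We will see in (4.5) that $K(P)\ge0$.

With $q(t)=e^{itH}qe^{-itH}$ we have
$$e^{-i\lambda\cdot q}e^{i\lambda\cdot q(t)}=\int^\oplus Y_{t,\lambda}(P)\,dP,\qquad Y_{t,\lambda}(P)=e^{itK(P+\lambda)}e^{-itK(P)}. \tag{3.1}$$

### 3.3. Main results and discussion

**Theorem 3.1.** *Let $d\ge1$, $\mu>-1/2$ and $g\neq0$. Suppose that $\hat\rho_1$ and $\hat\rho_2$ never vanish. There are $D>0$ and $\alpha>0$ such that the following holds, with*
$$c_0=8\pi^2g^2\hat\rho_1(0)^2\hat\rho_2(0)^2D^s$$
*in (2.1).*

*(i) $H(0)$ has a normalized ground state $\Psi_0$, unique up to a phase. For all $P\in\mathbb R^d$ and integers $n\ge1$,*
$$\big\|e^{-nK(P)}\Psi_0-e^{-nDP^2}\Psi_0\big\|\le Cn^{-\alpha}.$$

*(ii) For every $\Lambda>0$ there is $C$ such that, for all $P\in\mathbb R^d$, $t\ge1$ and $|\lambda|\le\Lambda t^{1/\gamma-1}$,*
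$$\big|\langle\Psi_0,Y_{t,\lambda}(P)\Psi_0\rangle-\mathbf E_P\,e^{i\lambda\cdot X_t}\big|\le C\big(|P|^\alpha+t^{-\alpha}\big).$$

*(iii) For every unit vector $\psi\in\mathcal H$, the distribution of $q/t^{1-1/\gamma}$ in the state $e^{-itH}\psi$ converges weakly, as $t\to\infty$, to the law of $2Dc_0^{-1/\gamma}X_*$.*

Part (iii) is the main result. By Lemma 2.1, the mean velocity $q(t)/t$ has exact order $t^{-1/\gamma}$ in probability. The probability of finding the particle in a ball of radius $o(t^{1-1/\gamma})$ tends to zero. Note that $1-1/\gamma>2/3$. The coupling constant and the form factors affect only the scale of the limit.

Part (i) identifies $1/(2D)$ as the mass of the dressed particle. This mass cannot be read off from $\inf\operatorname{spec}H(P)$, which is constant in $P$ [7]. Part (ii) says that the linear Boltzmann equation with kernel (2.1) gives the position of a slow dressed particle with an error that does not grow in time.

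The hypothesis on the form factors is that of [7, Theorem 3.1(iii)]. Parts (i) and (ii) use only $\hat\rho_1(0)\hat\rho_2(0)\ne0$. Our method does not reach the linear friction case $\mu=-1/2$, and it gives no rate of convergence in (iii).

### 3.4. Strategy of the proof

Part (i) uses the Feynman–Kac formula. Central limit theorems for such path measures are known [5, 19]. We use the renewal structure found by Mukherjee and Varadhan [20] and developed by Betz and Polzer [4]. From it we extract estimates in operator norm with polynomial errors.

For (ii) we evolve a dressed particle during a small fraction of its lifetime. We show that it either survives or emits one boson, with the probabilities given by (2.1). We then remove the emitted boson. This changes the *entire* future of the particle only slightly, by an estimate in the spirit of the bounds through bath correlation functions in [18]. The errors are powers of the current momentum. Since the momentum decreases geometrically, they can be summed over the infinitely many emissions.

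For (iii) we take a weak limit $Y$ of the rescaled characteristic operators. It commutes with $H$ and with the asymptotic annihilation operators [10]. If $Y$ were not the predicted scalar, some invariant subspace would contain states that cannot radiate. We show that such states are close to a slow dressed particle, which contradicts (ii). The use of non-vanishing form factors here goes back to the Wiener condition of [17], and the compactness argument is modelled on [14].

**Conventions.** Constants $C,c>0$ depend on the model. The exponent $\alpha>0$ may be decreased finitely many times. We write $\Pi_\delta$ for the projection onto the states with no boson of frequency $\omega<\delta$. We fix $\theta$ with $2/(s+1)<\theta<1$, so that also $\theta s>1$.

## 4. Proof of (i): The dressed particle

We prove the following stronger statement. Part (i) follows from (4.1) and (A.3).

**Proposition 4.1.** *$H(0)$ has a unique ground state $\Psi_0$. For small $\epsilon>0$, put $n=\lfloor1/\epsilon\rfloor$ and $\delta=\epsilon^\theta$. Then, for all $P$ and all $\Phi\in\mathcal F$,*
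$$\big\|e^{-nK(P)}\Pi_\delta-e^{-nDP^2}|\Psi_0\rangle\langle\Psi_0|\big\|\le C\epsilon^\alpha, \tag{4.1}$$
$$\int\hat\rho_1(\xi)^2\,\|\mathbf 1(K(P-\xi)\le4\epsilon)\Phi\|^2d\xi\le C\epsilon^{d/2}\|\Phi\|^2, \tag{4.2}$$
$$\int_{D(P-\xi)^2>8\epsilon}\hat\rho_1(\xi)^2\,\|\mathbf 1(K(P-\xi)\le4\epsilon)\Psi_0\|^2d\xi\le C\epsilon^{d/2+\alpha}. \tag{4.3}$$

### 4.1. The Feynman–Kac formula

Let $B$ be Brownian motion with generator $\Delta$. Define
$$w(t)=\int J(\omega)e^{-\omega t}d\omega\le C(1+t)^{-1-s},\qquad V(x)=\int\hat\rho_1(\xi)^2e^{i\xi\cdot x}d\xi,$$
$$S_n=\iint_{0<t<t'<n}w(t'-t)V(B_{t'}-B_t)\,dt\,dt',\qquad u_\ell=-\int_0^\ell e^{-t\omega-i\xi\cdot B_t}h\,dt .$$
Let $u'_\ell$ be the same functional as $u_\ell$ of the reversed path $t\mapsto B_{n-t}-B_n$. With $F_n(u)=e^{a^*(u)}e^{-nH_f/2}$, the Feynman–Kac formula for fiber Hamiltonians [15] reads
$$e^{-nH(P)}=\mathbb E\big[e^{S_n}F_n(u_n)\,e^{i(P-P_f)\cdot B_n}F_n(u_n')^*\big]. \tag{4.4}$$

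Since $|u_n|\le|h|\min(n,1/\omega)$, (A.4) bounds $F_n(u_n)$ and $F_n(u_n')$ uniformly in $n$ and in the path. Put $Z_n=\mathbb E\,e^{S_n}=\langle\Omega,e^{-nH(0)}\Omega\rangle$. Then $\|e^{-nH(P)}\|\le CZ_n$, and therefore
$$K(P)\ge0,\qquad c\le Z_ne^{nE_g}\le1 . \tag{4.5}$$

Let $\mathbb P_n$ be the path measure with density $e^{S_n}/Z_n$, and $\mathbb E_n$ its expectation. The identity $\langle\Omega,e^{-nH(P)}\Omega\rangle=Z_n\mathbb E_ne^{iP\cdot B_n}$ extends analytically to $P=-iy$, $y\in\mathbb R^d$. Since $\operatorname{Re}H(-iy)\ge E_g-y^2$, we get
$$\mathbb E_ne^{y\cdot B_n}\le Ce^{ny^2}. \tag{4.6}$$

Put $\ell=\lceil\sqrt n\,\rceil$, $\mathbf e(u)=e^{a^*(u)}\Omega$ and $G=|\mathbf e(u_\ell)\rangle\langle\mathbf e(u'_\ell)|$. We claim that
$$e^{-nK(P)}\Pi_\delta=Z_ne^{nE_g}\,\mathbb E_n\big[e^{iP\cdot B_n}(G+G')\big],\qquad\|G'\|\le Cn^{-\alpha}, \tag{4.7}$$
with $G'$ independent of $P$. Indeed,
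$$F_n(u_n')^*\Pi_\delta=e^{-nH_f/4}\Pi_\delta F_{n/2}(u_n')^*\Pi_\delta,$$
and $e^{-nH_f/4}\Pi_\delta$ is within $e^{-n\delta/4}$ of $|\Omega\rangle\langle\Omega|$. Making this replacement in (4.4) produces $|\mathbf e(u_n)\rangle\langle\mathbf e(\mathbf 1_{\omega\ge\delta}u_n')|$. The map $\mathbf e$ is Lipschitz on bounded sets, and
$$\|\mathbf 1_{\omega<\delta}u_n'\|^2\le C\delta^{s-1},\qquad \|u_n-u_\ell\|^2+\|u'_n-u'_\ell\|^2\le C\ell^{1-s}.$$
This proves (4.7).

### 4.2. The renewal structure

Let $M=V(0)=\max|V|$. Given $B$, let $\Xi$ be a Poisson process of intervals $[t,t']\subset[0,n]$ with intensity
$$w(t'-t)\big(M+V(B_{t'}-B_t)\big)\le 2Mw(t'-t).$$
We use $\mathbb P_n$ also for the joint law of $(B,\Xi)$. Up to normalization, this law is Wiener measure times
$$\sum_k\frac1{k!}\prod_{i=1}^k w(t_i'-t_i)\big(M+V(B_{t_i'}-B_{t_i})\big)\,dt_i\,dt_i' . \tag{4.8}$$
Call an integer a *cut* if it is not interior to an interval of $\Xi$. Call $(j,j+1)$ *free* if it meets no interval of $\Xi$. The weight (4.8) factorizes at cuts, and it does not depend on the increments of $B$ inside free intervals.

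**Lemma 4.2.** *Let $I\subset[0,n]$ have integer endpoints and length $m$. Let $\mathcal A$ be the event that no interval of $\Xi$ longer than $m^\theta$ meets $I$. Let $\mathcal A'\subset\mathcal A$ be the event that, in addition, $I$ contains at least $cm$ free intervals. Then*
$$\mathbb P_n(\mathcal A^c\mid B)\le Cm^{-\alpha},\qquad\mathbb P_n(\mathcal A\setminus\mathcal A'\mid B)\le Ce^{-m^\alpha}.$$

*Proof.* The expected number of long intervals meeting $I$ is at most $2M\int_{m^\theta}^\infty(m+t)w(t)dt\le Cm^{1-\theta s}$. A given unit interval meets no short interval with probability at least $\exp(-2M\int(1+t)w(t)dt)>0$. These events are independent within each residue class of $j$ modulo $\lceil m^\theta\rceil+2$. Apply Chernoff's bound in each class. ∎

**Lemma 4.3.** *Let $f$ be a Schwartz function, $\check f(x)=\int f(Q)e^{iQ\cdot x}dQ$, and $[f]=\|\check f\|_1+\|\check f\|_\infty$. For large $n$,*
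$$\mathbb E_n|\check f(B_n)|\le Cn^{-d/2}[f], \tag{4.9}$$
$$\|\mathbb E_n[\check f(B_n)G]\|\le C\int|f(Q)|e^{-cnQ^2}dQ+Cn^{-d/2-\alpha}[f], \tag{4.10}$$
$$\|\mathbb E_n[e^{iP\cdot B_n}G]\|\le C\big(e^{-cnP^2}+n^{-\alpha}\big). \tag{4.11}$$

*Proof.* Use Lemma 4.2 with $I=[\ell,n-\ell]$. Condition on $\Xi$ and on the increments outside the free intervals in $I$. This fixes $G$. On $\mathcal A'$, the variable $B_n$ is then Gaussian with variance at least $cn$ in each coordinate.

Since $\mathbb P_n(\mathcal A\mid B)\ge1/2$, we have $\mathbb E_n|\check f(B_n)|\le2\mathbb E_n[|\check f(B_n)|\mathbf 1_{\mathcal A}]$. Splitting $\mathcal A$ into $\mathcal A'$ and $\mathcal A\setminus\mathcal A'$ gives (4.9). In (4.10), the event $\mathcal A^c$ contributes at most $Cn^{-\alpha}\mathbb E_n|\check f(B_n)|$. The event $\mathcal A\setminus\mathcal A'$ is negligible, and the Gaussian integral on $\mathcal A'$ gives the first term. The proof of (4.11) is the same. ∎

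Multiply the unnormalized measure (4.8) by $\exp(nE_g-nM\int_0^\infty w)$. Its total mass becomes
$$\mathsf u_n=\langle\Omega,e^{-nK(0)}\Omega\rangle\,\exp\Big(-M\int J(\omega)\frac{1-e^{-n\omega}}{\omega^2}\,d\omega\Big).$$
This sequence decreases from $\mathsf u_0=1$ to a limit $\mathsf u_\infty>0$, by (4.5).

Let $\mathbb Q$ be the resulting weight on pieces without interior cuts. Denote by $L$ the length of a piece and by $\mathsf X$ its displacement. Factorization gives $\mathsf u_n=\sum_j\mathbb Q(L=j)\mathsf u_{n-j}$. The series $\sum\mathsf u_nx^n$ is finite for $x<1$ and diverges at $x=1$, so $\mathbb Q$ is a probability. Thus $\mathbb P_n$ is the law of independent pieces, conditioned on having a renewal at $n$.

We need three facts about $\mathbb Q$.

*Tail of $L$.* By Lemma 4.2, the $\mathbb P_n$-probability that $[m,2m]$ contains no cut is at most $Cm^{-\alpha}$. Consider the configurations in which a piece longer than $2m$ starts at some $i<m$, and let $n\to\infty$. This bounds the same probability below by $\mathsf u_\infty^2\,m\,\mathbb Q(L>2m)$. Hence $\mathbb Q(L>m)\le Cm^{-1-\alpha}$. Write $\bar L$ for the mean of $L$.

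*Rate of convergence of $\mathsf u_n$.* The renewal identity $\sum_{j=0}^n\mathbb Q(L>j)\mathsf u_{n-j}=1$ gives $\mathsf u_\infty=1/\bar L$. Since $\mathsf u_n$ is decreasing, it also gives $0\le\mathsf u_n-\mathsf u_\infty\le Cn^{-\alpha}$.

*Moments of $\mathsf X$.* The restriction of $\mathbb Q$ to $\{L=m\}$ is dominated by $\mathbb P_m$. By (4.6), the event $|\mathsf X|>m^{1/2+\beta}$ has stretched-exponentially small weight there, for each $\beta>0$. So $L^{1+\alpha}$ and $|\mathsf X|^{2+\alpha}$ are $\mathbb Q$-integrable for small $\alpha$. Rotation invariance yields
$$\mathbb Q[e^{iP\cdot\mathsf X}]=1-D\bar LP^2+O(|P|^{2+\alpha}),\qquad D:=\frac{\mathbb Q[\mathsf X^2]}{2d\bar L}. \tag{4.12}$$
Pieces with $L=1$ and no interval have positive weight and a Gaussian displacement. Hence $D>0$.

**Lemma 4.4.** *There are uniformly bounded vectors $\Theta_n$ such that, uniformly in $P$,*
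$$\mathbb E_n[e^{iP\cdot B_n}G]=e^{-nDP^2}|\Theta_n\rangle\langle\Theta_n|+O(n^{-\alpha}).$$

*Proof.* Fix a small $\beta>0$. By (4.11) we may assume $P^2\le n^{\beta-1}$. Put $\mathsf u_n(P)=\mathsf u_n\mathbb E_ne^{iP\cdot B_n}$. We first show
$$\mathsf u_n(P)=\mathsf u_\infty e^{-nDP^2}+O(n^{-\alpha}). \tag{4.13}$$
Let $m=n^{1-2\beta}$ and $j=\lfloor(n-2m)/\bar L\rfloor$. Take $j$ independent pieces, and put $n'=n-\sum_{i\le j}L_i$. The von Bahr–Esseen inequality [2] gives $n'\in[m,3m]$ outside an event of probability $Cn/m^{1+\alpha}$. This is a negative power of $n$ if $\beta$ is small. Conditioning on these pieces gives, up to this error,
$$\mathsf u_n(P)=\mathbb Q^{\otimes j}\big[e^{iP\cdot(\mathsf X_1+\dots+\mathsf X_j)}\,\mathsf u_{n'}(P);\ m\le n'\le3m\big].$$
By (4.6), $|\mathsf u_{n'}(P)-\mathsf u_\infty|\le C(|P|\sqrt m+m^{-\alpha})$. By (4.12), $\mathbb Q[e^{iP\cdot\mathsf X}]^j=e^{-nDP^2}+O(mP^2+n|P|^{2+\alpha})$. This proves (4.13).

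Now let $i$ be the first cut in $[\ell,n]$, and $n-i'$ the last cut in $[0,n-\ell]$. By Lemma 4.2, $i,i'\le2\ell$ outside an event of probability $O(n^{-\alpha})$. By (4.6), the two outer segments have displacements at most $n^{1/3}$, up to a negligible weight. Their contribution to the phase $e^{iP\cdot B_n}$ can therefore be dropped. Factorization and time reversal give
$$\mathsf u_n\mathbb E_n[e^{iP\cdot B_n}G]=\sum_{\ell\le i,i'\le2\ell}\mathsf u_{n-i-i'}(P)\,|\Theta^{(i)}\rangle\langle\Theta^{(i')}|+O(n^{-\alpha}).$$
Here $\Theta^{(i)}$ is the integral of $\mathbf e(u_\ell)$ over the initial segments whose first cut in $[\ell,\infty)$ is $i$. These segments have total weight at most one. Insert (4.13). ∎

### 4.3. Proof of Proposition 4.1

By (4.7) and Lemma 4.4, after rescaling $\Theta_n$,
$$e^{-nK(P)}\Pi_\delta=e^{-nDP^2}|\Theta_n\rangle\langle\Theta_n|+O(n^{-\alpha}).$$
By (4.5) and the spectral theorem, $K(0)$ has a non-trivial kernel. For a unit vector $\Psi$ in this kernel, (A.3) gives $\|(1-\Pi_\delta)\Psi\|\le Cn^{-\alpha}$. Hence $\Psi=\langle\Theta_n,\Psi\rangle\Theta_n+O(n^{-\alpha})$. So the kernel is one-dimensional, and $|\Theta_n\rangle\langle\Theta_n|=|\Psi_0\rangle\langle\Psi_0|+O(n^{-\alpha})$. This proves (4.1).

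By (4.4) and (4.9),
$$\Big\|\int f(Q)e^{-nK(Q)}dQ\Big\|\le Cn^{-d/2}[f]. \tag{4.14}$$
Take $f(Q)=\hat\rho_1(P-Q)^2$ and use $\mathbf 1(K\le4\epsilon)\le e^4e^{-nK}$. This gives (4.2).

Next take $f(Q)=\hat\rho_1(P-Q)^2(1-e^{-Q^2/R^2})$ with $R^2=\epsilon^{1-\beta}$. Then $[f]\le C$. Split $\Psi_0=\Pi_\delta\Psi_0+(1-\Pi_\delta)\Psi_0$. Treat the first term by (4.7), (4.9) and (4.10), and the second by (4.14) and (A.3). We obtain
$$\int f(Q)\langle\Psi_0,e^{-nK(Q)}\Psi_0\rangle\,dQ\le C\epsilon^{d/2}(\epsilon^\alpha+\epsilon^\beta).$$
This controls the region $|P-\xi|\ge R$ in (4.3). The rest of the region has volume at most $C\epsilon^{(1-\beta)d/2}$. There, part (i) bounds the integrand by $C\epsilon^{\alpha}$, with $\alpha$ independent of $\beta$. Choosing $\beta$ small proves (4.3). ∎

## 5. Proof of (ii): The kinetic approximation for all times

In Sections 5.1 and 5.2 we let $\epsilon$ be small and assume
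$$DP^2\le\epsilon,\qquad\delta=\epsilon^\theta,\qquad T\ge0,\qquad\eta:=\epsilon^\kappa T\le1 .$$
Part (i) implies the spectral concentration
$$\big\|\mathbf 1\big(|K(P)-DP^2|>\epsilon^{1+\alpha}\big)\Psi_0\big\|\le C\epsilon^\alpha. \tag{5.1}$$
Fix $\chi\in C_c^\infty((-1,2);[0,1])$ with $\chi=1$ on $[0,3/2]$. Define
$$\Phi_t=e^{-itK(P)}\chi(K(P)/\epsilon)\Psi_0,\qquad c_P(t)=\langle\Psi_0,e^{-itK(P)}\Psi_0\rangle .$$
Then $\Phi_t$ has energy at most $2\epsilon$, and $\Phi_t=e^{-itK(P)}\Psi_0+O(\epsilon^\alpha)$.

### 5.1. The emission of one boson

**Lemma 5.1.** *We have*
$$\|e^{-iTK(P)}\Psi_0-c_P(T)\Psi_0\|\le C(\sqrt\eta+\epsilon^\alpha). \tag{5.2}$$
*Moreover, there is $A\in\mathfrak h$, supported in $\{\omega\le4\epsilon\}$, such that*
$$\int_{\omega<\delta}\|a(z)\Phi_T-A(z)\Psi_0\|^2dz\le C(\eta^2+\epsilon^\alpha),\qquad\int_{4\epsilon<\omega<\delta}\|a(z)\Phi_T\|^2dz\le C\epsilon^\alpha, \tag{5.3}$$
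$$\int\Big|\int|A(\omega,\xi)|^2d\omega-T\,r(P,P-\xi)\Big|\,d\xi\le C(\eta^2+\epsilon^\alpha). \tag{5.4}$$

*Proof.* **Step 1: the resonant part.** Write $K'=K(P-\xi)$ and $\mathcal B=\{\xi:D(P-\xi)^2\le8\epsilon\}$. Put $\pi_\xi=1$ for $\xi\in\mathcal B$, and $\pi_\xi=\mathbf 1(K'\le4\epsilon)$ otherwise.

The Fourier representation of $\chi$, (A.2) and (A.3) give $\|a(z)\Phi_0\|\le C|h|(\omega^{-1}+\epsilon^{-1})$. In Duhamel's formula (A.2), any component with $K'+\omega\ge4\epsilon$ is non-resonant. By Lemma A.1 it has norm at most $C|h|/\epsilon$. Hence
$$a(z)\Phi_T=-ih(z)\mathbf 1_{\omega\le4\epsilon}\int_0^Te^{-i(T-t)(K'+\omega)}\pi_\xi\Phi_t\,dt+\mathcal R(z), \tag{5.5}$$
$$\int_{\omega<\delta}\|\mathcal R(z)\|^2dz\le C(\delta^{s-1}+\delta^{s+1}\epsilon^{-2})\le C\epsilon^\alpha .$$
The last inequality uses the choice of $\theta$. This proves the second bound in (5.3).

For any vector-valued function $G(t,\xi)$, Plancherel's theorem in $\omega$ gives
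$$\int_{\omega\le4\epsilon}h^2\Big\|\int_0^Te^{it\omega}G(t,\xi)dt\Big\|^2dz\le C\epsilon^s\int_0^T\!\!\int\hat\rho_1(\xi)^2\|G(t,\xi)\|^2d\xi\,dt. \tag{5.6}$$
By (4.2) and $|\mathcal B|\le C\epsilon^{d/2}$, we also have $\int\hat\rho_1^2\|\pi_\xi\Phi\|^2d\xi\le C\epsilon^{d/2}\|\Phi\|^2$. Therefore
$$\|(1-\Pi_\delta)\Phi_T\|^2\le\int_{\omega<\delta}\|a(z)\Phi_T\|^2dz\le C(\eta+\epsilon^\alpha).$$
Apply the adjoint of (4.1) to the bounded vector $e^{nK(P)}\Phi_T$. It gives
$$\operatorname{dist}(\Pi_\delta\Phi_T,\mathbb C\Psi_0)\le C\epsilon^\alpha. \tag{5.7}$$
These two bounds prove (5.2).

**Step 2: the amplitude.** We make three changes in the main term of (5.5).

1. Replace $\Phi_t$ by $c_P(t)\Psi_0$, using (5.2).
2. Discard $\xi\notin\mathcal B$, using (4.3).
3. For $\xi\in\mathcal B$, replace $e^{-i(T-t)K'}\Psi_0$ by $c_{P-\xi}(T-t)\Psi_0$, using (5.2) with $8\epsilon$ in place of $\epsilon$.

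By (5.6), each change has squared $L^2(dz)$-norm at most $C\eta(\eta+\epsilon^\alpha)$. This proves (5.3), with
$$A(z)=-ih(z)\mathbf 1_{\omega\le4\epsilon}\mathbf 1_{\mathcal B}(\xi)\,e^{-iT\omega}\,\hat k(\omega),$$
$$\hat k(\omega)=\int_0^Te^{it\omega}k(t)\,dt,\qquad k(t)=c_{P-\xi}(T-t)\,c_P(t).$$

**Step 3: the rate.** Fix $\xi\in\mathcal B$, and put $\omega_*=D(P^2-(P-\xi)^2)\le\epsilon$. By (5.2), $|k|^2=1+O(\eta+\epsilon^\alpha)$ on $[0,T]$. Hence $\int|\hat k|^2=2\pi T(1+O(\eta+\epsilon^\alpha))$.

By (5.1), up to a uniform error $O(\epsilon^\alpha)$, we have $k(t)=\int e^{-it\nu}dm(\nu)$. Here $m$ is a complex measure of total variation at most one, supported within $C\epsilon^{1+\alpha}$ of $\omega_*$. So the integral of $|\hat k|^2$ over $|\omega-\omega_*|\ge2C\epsilon^{1+\alpha}$ is $O(T\epsilon^\alpha+\epsilon^{-1-\alpha})$.

The function $J(\omega)\mathbf 1_{0<\omega\le4\epsilon}$ is $O(\epsilon^s)$ everywhere. On the remaining window it equals $J_0(\omega_*)_+^s+O(\epsilon^{s+\alpha})$. Also $\hat\rho_1(\xi)^2=\hat\rho_1(0)^2+O(\epsilon)$. Since $2\pi J_0\hat\rho_1(0)^2(\omega_*)_+^s=r(P,P-\xi)$, we get
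$$\int|A|^2d\omega=T\,r(P,P-\xi)+O\big(\epsilon^s[T(\eta+\epsilon^\alpha)+\epsilon^{-1-\alpha}]\big).$$
Integrate over $\mathcal B$ and use $\kappa>1$. Outside $\mathcal B$ both terms in (5.4) vanish. ∎

### 5.2. The motion between emissions

**Lemma 5.2.** *Let $v=2DP$ and $|\lambda|\le\epsilon$. Then*
$$\big\|e^{-iTK(P+\lambda)}\Psi_0-e^{-iT\lambda\cdot v}e^{-iTK(P)}\Psi_0\big\|\le C\Big(\epsilon^\alpha+\frac{|\lambda|}\epsilon+|\lambda|\sqrt\epsilon\,T(\sqrt\eta+\epsilon^\alpha)\Big).$$

*Proof.* Write $K_b=K(P+b)=K_0+2b\cdot p+b^2$ and $R_b=(K_b+\epsilon)^{-1}$, and put $R=R_0$. Since $K_b\ge0$ for all $|b|=\sqrt\epsilon$, every unit vector $\hat b$ satisfies
$$\|R^{1/2}\,2\hat b\cdot p\,R^{1/2}\|\le\epsilon^{-1/2}. \tag{5.8}$$
For $|b|\le\sqrt\epsilon/4$, the Neumann series then gives $R_b=R-R(2b\cdot p)R+O(b^2\epsilon^{-2})$.

On the other hand, (5.1) at the scale $C\epsilon$ gives $R_b\Psi_0=(D(P+b)^2+\epsilon)^{-1}\Psi_0+O(\epsilon^{\alpha-1})$. Comparing the two expansions,
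$$\|R\,b\cdot(2p-v)\,R\Psi_0\|\le C(\epsilon^{\alpha-1}+b^2\epsilon^{-2}).$$
Take $b$ parallel to $\lambda$ with $|b|=\epsilon^{(1+\alpha)/2}$, and put $W=(\lambda/|\lambda|)\cdot(2p-v)$. After decreasing $\alpha$, we obtain $\|RWR\Psi_0\|\le C\epsilon^{\alpha-3/2}$. By (5.8), $\|RWR\|\le C\epsilon^{-3/2}$.

For $t\le T$, (5.1) and (5.2) show that $(K_0+\epsilon)\Phi_t$ lies within $C\epsilon(\sqrt\eta+\epsilon^\alpha)$ of $(DP^2+\epsilon)c_P(t)\Psi_0$. Hence $\|RW\Phi_t\|\le C\epsilon^{-1/2}(\sqrt\eta+\epsilon^\alpha)$. By (5.8), $\|(R_\lambda-R)W\Phi_t\|\le C|\lambda|/\epsilon\le C$. Consequently
$$\|\mathbf 1(K_\lambda\le4\epsilon)W\Phi_t\|\le C\sqrt\epsilon\,(\sqrt\eta+\epsilon^\alpha). \tag{5.9}$$

Up to $O(\epsilon^\alpha)$, the vector to be estimated is
$$-i\int_0^Te^{-i(T-t)K_\lambda}\big(|\lambda|W+\lambda^2\big)e^{-it\lambda\cdot v}\Phi_t\,dt .$$
On $\{K_\lambda\le4\epsilon\}$ use (5.9) and $\lambda^2\le|\lambda|\epsilon$. On $\{K_\lambda>4\epsilon\}$ the integral is non-resonant, because $K_0+\lambda\cdot v\le3\epsilon$ on the spectral support of $\Phi_t$. Since $p\,\mathbf 1(K_0\le2\epsilon)$ is uniformly bounded, Lemma A.1 bounds this part by $C|\lambda|/\epsilon$. ∎

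### 5.3. Removing the emitted bosons

In this subsection $\delta\in(0,1)$ is arbitrary. Let $\vartheta(\omega)=\vartheta_0(\omega/\delta)$, where $\vartheta_0$ is smooth, equal to $\pi/2$ on $[0,1/2]$ and equal to $0$ on $[1,\infty)$. On $\mathcal F\otimes\mathcal F$, let primes refer to the second factor. Define
$$U_\tau=\exp\Big(\tau\int\vartheta\,(a'^*a-a^*a')\,dz\Big),\qquad\mathcal U\Phi=U_1(\Phi\otimes\Omega).$$
The isometry $\mathcal U$ moves the bosons with $\omega\le\delta/2$ to the second factor. It leaves those with $\omega\ge\delta$ in place. For a family $Y(P)$ of operators on $\mathcal F$, put $\hat Y(P)=Y(P-P_f')$.

**Lemma 5.3.** *Let $\Phi=e^{-iTK(P)}\Phi^0$ with $\|\Phi^0\|=1$, and let $Y=Y_{t,\lambda}$. Then, uniformly in $t\ge0$ and $\lambda$,*
$$\big|\langle\Phi,Y(P)\Phi\rangle-\langle\mathcal U\Phi,\hat Y(P)\,\mathcal U\Phi\rangle\big|\le C\delta^{s-1}+o(1)\qquad(T\to\infty).$$
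*If $\Phi^0=\Pi_\delta\Phi^0$, the bound holds for all $T\ge0$ without the term $o(1)$.*

*Proof.* By density we may assume that $\Phi^0$ has finitely many bosons and smooth wave functions with compact support in $(0,\infty)\times\mathbb R^d$. The dynamics preserves $\mathcal D(N)$, which justifies the computations below.

Applying (A.2) twice gives
$$a(z)\hat Y(P)=\hat Y(P-\xi)a(z)+h(z)\int_0^te^{iu\omega}M_u(\xi)\,du,\qquad a'(z)\hat Y(P)=\hat Y(P-\xi)a'(z).$$
Here $\|M_u(\xi)\|\le2$, and $M_u(\xi)$ does not depend on $\omega$. The same relations hold for $\hat Y^*$, with other operators $M_u$.

Put $\Phi^\tau=U_\tau(\Phi\otimes\Omega)$ and differentiate $\langle\Phi^\tau,\hat Y(P)\Phi^\tau\rangle$ in $\tau$. The terms containing $\hat Y(P-\xi)$ cancel. Two terms remain, each having the modulus of an expression
$$\int_0^tdu\int dz\,\vartheta\,h\,e^{iu\omega}\,\langle a'(z)\Phi^\tau,M_u(\xi)\Phi^\tau\rangle .$$
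Now $a'(z)\Phi^\tau=\sin(\tau\vartheta)\,U_\tau(a(z)\Phi\otimes\Omega)$. With $m_\tau=\vartheta\sin(\tau\vartheta)$, the derivative is therefore bounded by
$$4\int_0^\infty du\int d\xi\,|\hat\rho_1(\xi)|\,\Big\|\int m_\tau(\omega)\sigma(\omega)e^{-iu\omega}a(z)\Phi\,d\omega\Big\| .$$

Insert (A.2) for $a(z)\Phi$. The term containing $a(z)\Phi^0$ vanishes if $\Phi^0=\Pi_\delta\Phi^0$. In general it decays rapidly in $u+T$, so it contributes $o(1)$. The other term contributes at most $C\int_0^\infty u\,|\mathcal C_\tau(u)|\,du$, where $\mathcal C_\tau(u)=\int m_\tau Je^{-iu\omega}d\omega$.

The function $m_\tau J$ is $\omega^s$ times a smooth cutoff at scale $\delta$. Hence $|\mathcal C_\tau(u)|\le C\delta^{s+1}(1+\delta u)^{-s-1}$. Since $s>1$, the contribution is at most $C\delta^{s-1}$. Integrate over $\tau\in[0,1]$. ∎

Write $\phi_t(P)=\langle\Psi_0,Y_{t,\lambda}(P)\Psi_0\rangle$.

**Lemma 5.4.** *In the setting of Lemma 5.1, let $\Phi=e^{-iTK(P)}\Psi_0$. Uniformly in $t\geq0$ and $\lambda$,*
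$$\langle\Phi,Y_{t,\lambda}(P)\Phi\rangle=(1-T\bar r(P))\,\phi_t(P)+T\int r(P,P')\phi_t(P')\,dP'+O(\eta^{3/2}+\epsilon^\alpha).$$

*Proof.* The vectors $\Phi$, $\Phi_T$ and $e^{-iTK(P)}\Pi_\delta\Psi_0$ differ by $O(\epsilon^\alpha)$. By Lemma 5.3 it suffices to compute $\langle\mathcal U\Phi_T,\hat Y(P)\,\mathcal U\Phi_T\rangle$.

Put $\Upsilon=(1-\Pi_\delta)\Phi_T-a^*(A)\Pi_\delta\Psi_0$. Then $\Pi_\delta\Upsilon=0$, so (5.3) gives
$$\|\Upsilon\|^2\le\int_{\omega<\delta}\|a(z)\Upsilon\|^2dz\le C(\eta^2+\epsilon^\alpha).$$
The component of $\mathcal U\Upsilon$ in $\mathcal F\otimes\Omega$ has norm at most $\|\Pi_{\delta/2}(1-\Pi_\delta)\Phi_T\|$. This is $O(\epsilon^\alpha)$ by the second bound in (5.3), since $4\epsilon<\delta/2$. Together with (5.7), we obtain
$$\mathcal U\Phi_T=c\,\Psi_0\otimes\Omega+\Psi_0\otimes a^*(A)\Omega+\Upsilon'+O(\epsilon^\alpha),$$
where $c\in\mathbb C$, $\Upsilon'\perp\mathcal F\otimes\Omega$ and $\|\Upsilon'\|\le C(\eta+\epsilon^\alpha)$.

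The operator $\hat Y(P)$ commutes with $N'$, so the first term has no cross terms with the next two. Also $\|A\|^2\le C(\eta+\epsilon^\alpha)$ by (5.4). The expectation is therefore
$$|c|^2\phi_t(P)+\int|A(z)|^2\phi_t(P-\xi)\,dz+O(\eta^{3/2}+\epsilon^\alpha).$$
Taking norms gives $|c|^2=1-\|A\|^2+O(\eta^{3/2}+\epsilon^\alpha)$. Conclude by (5.4). ∎

### 5.4. Iteration

Fix a large time $t_*$ and $|\lambda|\le\Lambda t_*^{1/\gamma-1}$. For bounded $t_*$, (ii) is trivial. Put
$$\varphi_t(P)=\mathbf E_Pe^{i\lambda\cdot X_t},\qquad\Delta(P)=\sup_{0\le t\le t_*}|\phi_t(P)-\varphi_t(P)|\le2 .$$
Let $\beta>0$ be small compared with $\alpha$ and with $\kappa-3/2$. Define $\epsilon_*$ by $t_*=\epsilon_*^{\beta/4-\kappa}$. Then
$$|\lambda|\le\Lambda\,\epsilon_*^{\,\kappa-1/2-\beta/4+\beta/(4\gamma)}. \tag{5.10}$$

*Very small momenta.* Suppose $DP^2\le\epsilon_*$. Apply (5.2) and Lemma 5.2 with $\epsilon=\epsilon_*$ and $T=t\le t_*$. Here $\eta\le\epsilon_*^{\beta/4}$ and $|\lambda|\sqrt{\epsilon_*}\,t_*\le\Lambda\epsilon_*^{\beta/(4\gamma)}$. So $\phi_t(P)=1+O(\epsilon_*^{\beta/(4\gamma)})$. The same holds for $\varphi_t(P)$, because $|\mathsf P_t|$ does not increase. Thus
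$$\Delta(P)\le C\epsilon_*^{\beta/(4\gamma)}\qquad\text{if }DP^2\le\epsilon_*. \tag{5.11}$$

*Small momenta.* Suppose $\epsilon:=DP^2\in(\epsilon_*,\epsilon_0]$, with $\epsilon_0$ a small constant. Choose $T=\epsilon^{\beta-\kappa}$, so that $\eta=\epsilon^\beta$. By (5.10), $|\lambda|\le\epsilon$ and $|\lambda|\sqrt\epsilon\,T\le\Lambda\eta^{3/4}$. By the choice of $\beta$, both $\epsilon^\alpha$ and $|\lambda|/\epsilon$ are $O(\eta^{5/4})$.

For $t\le T$, both $\phi_t(P)$ and $\varphi_t(P)$ equal $1+O(\eta^{3/4})$. For later times use
$$\phi_{T+t}(P)=\langle e^{-iTK(P+\lambda)}\Psi_0,\,Y_{t,\lambda}(P)\,e^{-iTK(P)}\Psi_0\rangle .$$
Lemmas 5.2 and 5.4 give
$$\phi_{T+t}(P)=e^{iT\lambda\cdot v}\Big[(1-T\bar r(P))\phi_t(P)+T\int r(P,P')\phi_t(P')dP'\Big]+O(\eta^{5/4}).$$
The function $\varphi$ satisfies the same relation, as one sees by conditioning on the number of jumps in $[0,T]$.

Subtract the two relations and take the supremum over $t$. Either $\Delta(P)\le C\eta^{3/4}$, or
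$$\Delta(P)\le(1-T\bar r(P))\Delta(P)+T\bar r(P)\,\mathbf E_P\Delta(\mathsf p_1)+C\eta^{5/4}.$$
Since $T\bar r(P)$ is a constant multiple of $\eta$, in both cases
$$\Delta(P)\le\mathbf E_P\Delta(\mathsf p_1)+C|P|^{\beta/2}.$$
Iterate this along the chain $\mathsf p_j$ until it enters the region of (5.11). We have $\mathbf E_P|\mathsf p_j|^{\beta/2}=|P|^{\beta/2}(\mathbf E|\zeta|^{\beta/2})^j$, and this is summable in $j$. Therefore
$$\Delta(P)\le C|P|^{\beta/2}+C\epsilon_*^{\beta/(4\gamma)}.$$
For $DP^2>\epsilon_0$ this bound is trivial. Part (ii) follows. ∎

## 6. Proof of (iii): Arbitrary initial states

Fix $\lambda\in\mathbb R^d$ and put $\lambda_t=t^{1/\gamma-1}\lambda$. Let $F$ be the value at $\lambda$ of the characteristic function of $2Dc_0^{-1/\gamma}X_*$. Let $Y$ be a weak limit of $e^{i\lambda_t\cdot q(t)}$ along a sequence $t\to\infty$. By weak compactness and Lévy's continuity theorem, it suffices to prove that $Y=F$.

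### 6.1. Properties of the limit

Since $\lambda_t\to0$, $Y$ is also the weak limit of the operators (3.1) with $\lambda=\lambda_t$. So $Y=\int^\oplus Y(P)dP$. By (ii) and Lemma 2.1,
$$|\langle\Psi_0,Y(P)\Psi_0\rangle-F|\le C|P|^\alpha\quad\text{for a.e. }P. \tag{6.1}$$
The commutator $[H,e^{i\lambda_t\cdot q}]$ is $O(|\lambda_t|)$ on states of bounded energy. Hence $Y$ commutes with $H$.

Lemma 5.3 is uniform in $t$ and $\lambda$. We may therefore integrate it over $P$ and pass to the weak limit. For every unit vector $\psi$, with $\psi_T=e^{-iTH}\psi$, this gives
$$\limsup_{T\to\infty}\big|\langle\psi_T,Y\psi_T\rangle-\langle\mathcal U\psi_T,\hat Y\,\mathcal U\psi_T\rangle\big|\le C\delta^{s-1}. \tag{6.2}$$

For $f\in C_c^\infty((0,\infty)\times\mathbb R^d)$, put $a_t(f)=e^{itH}a(e^{-it\omega}f)e^{-itH}$. The derivative of $a_t(f)$ is a bounded operator whose norm decays rapidly. So $\|a_t(f)-b(f)\|\to0$, where
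$$b(f)=a(f)-i\int_0^\infty e^{iuH}\langle e^{-iu\omega}f,e^{-i\xi\cdot q}h\rangle e^{-iuH}du . \tag{6.3}$$
We have $e^{-itH}b(f)e^{itH}=b(e^{-it\omega}f)$. Hence $b(f)$ lowers the energy by at least $\min\{\omega:(\omega,\xi)\in\operatorname{supp}f\}$.

The operator $a_t(f)$ commutes with $e^{\pm i\lambda_t\cdot q(t)}$. It follows that $Y$ and $Y^*$ commute with the bounded operators $b(f)\mathbf 1(K\le E')$, for all $E'$.

Suppose now that $Y\ne F$. Then for one of $Z=\pm\operatorname{Re}(Y-F)$, $\pm\operatorname{Im}(Y-F)$ and some $c_1>0$, the space
$$\mathcal M=\operatorname{Ran}\mathbf 1(Z\ge c_1)$$
is non-zero. It reduces $K$, and $b(f)$ maps its vectors of bounded energy into $\mathcal M$. Let $E=\inf\operatorname{spec}K|_{\mathcal M}$.

### 6.2. States that cannot radiate

**Lemma 6.1.** *For each $\delta\in(0,1)$ there is a unit vector $\psi\in\mathcal M$, with spectral support in $[E,E+\delta]$, such that*
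$$\int_{\omega>\delta/2}\big\|a(z)\psi+h(z)(|K-E|+\omega)^{-1}e^{-i\xi\cdot q}\psi\big\|^2dz\le\delta, \tag{6.4}$$
$$|\langle\psi,Y\psi\rangle-\langle\mathcal U\psi,\hat Y\,\mathcal U\psi\rangle|\le C\delta^{s-1}. \tag{6.5}$$

*Proof.* Let $0<\nu\le\delta/12$. Take a unit vector $\psi_0\in\mathcal M$ with spectral support in $[E,E+\nu]$, and put $\psi_T=e^{-iTK}\psi_0$. If $f$ is supported in $\{\omega>\nu\}$, then $b(f)\psi_T$ lies in $\mathcal M$ and has energy below $E$. So it vanishes. By (6.3), as distributions on $\{\omega>\nu\}$,
$$a(z)\psi_T=ih(z)\int_0^\infty e^{iu(\omega+K)}e^{-i\xi\cdot q}\psi_{T+u}\,du. \tag{6.6}$$

Let $\pi_-=\mathbf 1(K\le E-2\nu)$ and $\pi_+=1-\pi_-$. Define
$$G(u,\xi)=\mathbf 1_{u\geq0}\,\hat\rho_1(\xi)\,e^{iuK}\pi_-e^{-i\xi\cdot q}\psi_u .$$
This is a bounded function of $u$ with values in $L^2(d\xi;\mathcal H)$. We claim that it is square integrable in $u$.

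Outside the interval $[2\nu,E+\nu]$, Lemma A.1 bounds its Fourier transform by a constant over the distance to that interval. On $(\nu,E+1)$, formula (6.6) identifies the Fourier transform with $\pi_-a(z)\psi_0/(i\sigma(\omega))$. This is square integrable there, because $\sigma$ does not vanish and $\psi_0\in\mathcal D(H_f^{1/2})$. The claim follows from Plancherel's theorem.

The $\pi_-$ component of (6.6) therefore tends to zero in $L^2(dz)$ as $T\to\infty$. Also $\|G(T,\cdot)\|\to0$ along a sequence $T\to\infty$.

For $\omega>\delta/2$, the $\pi_+$ component is non-resonant. By Lemma A.1 it equals $-h\mathcal Y\psi_T$, where $\|\mathcal Y\|\le2/\omega$ and
$$(K-E+\omega)\mathcal Y\psi_T=\pi_+e^{-i\xi\cdot q}\psi_T+\mathcal Y(K-E)\psi_T .$$
Hence
$$\mathcal Y\psi_T=(|K-E|+\omega)^{-1}\pi_+e^{-i\xi\cdot q}\psi_T+O(\nu/\omega^2).$$
Removing $\pi_+$ from this expression changes the left side of (6.4) by an amount controlled by $\|G(T,\cdot)\|$.

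Choose $\nu$ small, and then $T$ large along the sequence. Then $\psi=\psi_T$ satisfies (6.4), and (6.2) gives (6.5). ∎

### 6.3. A compactness argument

Let $K^\delta(Q)$ be $K(Q)$ with the coupling function $h$ replaced by $\mathbf 1_{\omega\ge\delta}h$, and the same constant $E_g$ subtracted. Uniformly in $Q$,
$$\|(K(Q)-K^\delta(Q))(K(Q)+1)^{-1/2}\|\le C\delta^{s/2}. \tag{6.7}$$
In particular, $K^\delta(Q)\to K(Q)$ in the norm resolvent sense, uniformly in $Q$. For a unit vector $\Phi\in\operatorname{Ran}\Pi_\delta$ and $E'\le E$, define
$$\mathcal D_\delta(\Phi,Q,E')=\|(K^\delta(Q)-E')\Phi\|^2+\int_{\omega>\delta}\big\|a(z)\Phi+h(z)(|K^\delta(Q-\xi)-E'|+\omega)^{-1}\Phi\big\|^2dz .$$

**Lemma 6.2.** *If $\delta_j\to0$ and $\mathcal D_{\delta_j}(\Phi_j,Q_j,E_j)\to0$, then $Q_j\to0$ and $\operatorname{dist}(\Phi_j,\mathbb C\Psi_0)\to0$.*

*Proof.* By (6.7), the $E_j$ are bounded and $\|(K(Q_j)-E_j)\Phi_j\|\to0$. Up to an error tending to zero in $L^2(dz)$, we have $\|a(z)\Phi_j\|\le|h|/\omega$. So $\langle\Phi_j,N\Phi_j\rangle$ is bounded, and the distributions of $P_f$ in the states $\Phi_j$ are tight. Since $\|(Q_j-P_f)\Phi_j\|$ is bounded, the $Q_j$ are bounded.

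Pass to a subsequence with $Q_j\to Q$ and $E_j\to E'$. By dominated convergence,
$$\int\|a(z)\Phi_j-\mathsf v(z)\Phi_j\|^2dz\to0,\qquad\mathsf v(z)=-h(z)(|K(Q-\xi)-E'|+\omega)^{-1}.$$
The operator $\mathsf v(z)$ is norm continuous in $z$, and $\|\mathsf v(z)\|\le|h|/\omega$. So $\mathsf v$ can be approximated in $L^2(dz;\mathcal B(\mathcal F))$ by finite sums $\sum f_i(z)B_i$.

Let $\pi$ be the projection in $\mathfrak h$ onto the span of the $f_i$. Then
$$\limsup_j\langle\Phi_j,d\Gamma(1-\pi)\Phi_j\rangle=\limsup_j\|((1-\pi)\otimes1)\,a(\cdot)\Phi_j\|^2_{\mathfrak h\otimes\mathcal F}$$
is as small as we wish. The operators $\Gamma(\pi)\mathbf 1(N\le m)$ have finite rank, so $(\Phi_j)$ is relatively compact.

Every limit point is an eigenvector of $K(Q)$. By Proposition B.1, $Q=0$ and the limit point is a multiple of $\Psi_0$. This applies to every subsequence, which proves the lemma. ∎

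### 6.4. End of the proof

Take $\psi$ from Lemma 6.1 and let $\delta\to0$. By (6.4), the expected number of bosons with $\delta/2<\omega<\delta$ tends to zero. So in (6.5) we may replace $\mathcal U$, with an error $o(1)$, by the isometry that moves exactly the bosons with $\omega<\delta$.

Regard $\psi$ as a function of $P$ and of the configuration $(z_1,\dots,z_m)$ of the bosons with $\omega<\delta$, with values in $\operatorname{Ran}\Pi_\delta$. Its squared norm is a probability density. Denote the corresponding expectation by $\mathbb E_\psi$. Let $\Phi$ be the normalized value of $\psi$, and put
$$Q=P-\sum_i\xi_i,\qquad E'=E-\sum_i\omega_i .$$
Then (6.5) reads
$$\langle\psi,Y\psi\rangle=\mathbb E_\psi\langle\Phi,Y(Q)\Phi\rangle+o(1).$$

By (6.7) and dominated convergence, we may replace $K$ by $K^\delta$ in (6.4) and in $\|(K-E)\psi\|\le\delta$, with errors $o(1)$. In the present representation, $K^\delta-E$ acts as $K^\delta(Q)-E'$. Hence $\mathbb E_\psi\mathcal D_\delta(\Phi,Q,E')\to0$.

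By Lemma 6.2, $|Q|+\operatorname{dist}(\Phi,\mathbb C\Psi_0)\to0$ in probability. The law of $Q$ is absolutely continuous, so (6.1) applies and gives $\langle\psi,Y\psi\rangle\to F$. Thus $\langle\psi,Z\psi\rangle\to0$. This contradicts $Z\ge c_1$ on $\mathcal M$. Hence $Y=F$, and Theorem 3.1 is proved. ∎

## Appendix A. Estimates in Fock space

We use the standard pull-through formula and its integrated form, valid for almost every $z$:
$$(K(P-\xi)+\omega)\,a(z)\Phi=a(z)K(P)\Phi-h(z)\Phi, \tag{A.1}$$
$$a(z)e^{-itK(P)}\Phi=e^{-it(K(P-\xi)+\omega)}a(z)\Phi-ih(z)\int_0^te^{-i(t-u)(K(P-\xi)+\omega)}e^{-iuK(P)}\Phi\,du. \tag{A.2}$$
Formula (A.2) holds for $\Phi$ in the form domain of $K(P)$ and for $\Phi\in\mathcal D(N^{1/2})$. Formula (A.1) holds if $K(P)\Phi$ is in the form domain. For a normalized ground state $\Psi$, (A.1) and $K\ge0$ give
$$\|a(z)\Psi\|\le|h(z)|/\omega,\qquad\|(1-\Pi_\delta)\Psi\|^2\le\int_{\omega<\delta}\frac{h^2}{\omega^2}\,dz\le C\delta^{s-1}. \tag{A.3}$$

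Put $|u|_t^2=\|u\|^2+\|u/\sqrt{t\omega}\|^2$. The bound $\|a(u)^m\Phi\|\le\|u/\sqrt\omega\|^m\|H_f^{m/2}\Phi\|$ gives $\|a(u)^me^{-tH_f/2}\|\le\sqrt{m!}\,\|u/\sqrt{t\omega}\|^m$. Normal ordering of $a(u)^ma^*(u)^m$ then gives $\|a^*(u)^me^{-tH_f/2}\|\le\sqrt{m!}\,|u|_t^m$. Hence
$$\|e^{a^*(u)}e^{-tH_f/2}\|\le\sum_{m\ge0}|u|_t^m/\sqrt{m!}. \tag{A.4}$$

**Lemma A.1.** *Let $A_1,A_2$ be self-adjoint, with spectra contained in two half-lines at distance $\Delta>0$. Let $X$ be bounded. Then $A_1\mathcal Y-\mathcal YA_2=X$ has a solution with $\|\mathcal Y\|\le\|X\|/\Delta$. Moreover,*
$$\Big\|\int_0^Te^{itA_1}Xe^{-itA_2}dt\Big\|\le\frac{2\|X\|}\Delta ,$$
*and the Abel limit of $i\int_0^\infty e^{itA_1}Xe^{-itA_2}dt$ is $-\mathcal Y$.*

*Proof.* By symmetry, assume that the spectrum of $A_1$ lies on the right. Take $\mathcal Y=\int_0^\infty e^{-uA_1}Xe^{uA_2}du$. The integrand in the statement is the derivative of $-ie^{itA_1}\mathcal Ye^{-itA_2}$, which gives the bound. With an Abel factor $e^{-\varepsilon t}$, the same computation applies with $A_1+i\varepsilon$ in place of $A_1$. Let $\varepsilon\to0$. ∎

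## Appendix B. Eigenvectors of the fiber Hamiltonians

This auxiliary fact was used in Lemma 6.2.

**Proposition B.1.** *Under the hypotheses of Theorem 3.1, let $K(P)\Psi=E\Psi$ with $\|\Psi\|=1$. Then $E=0$, $P=0$ and $\Psi\in\mathbb C\Psi_0$.*

*Proof.* If $E=0$, apply (4.1) to $\Psi$ and let $\epsilon\to0$. Since $\Pi_\delta\Psi\to\Psi$, this gives $P=0$ and $\Psi\in\mathbb C\Psi_0$.

Suppose that $E>0$, and put $L(Q)=K(Q)-E$. Let $\mathcal N_m$ be the closed span of the vectors
$$f_m(L(Q_m))\cdots f_1(L(Q_1))\Psi,$$
with arbitrary $Q_j$ and bounded Borel functions $f_j$. In particular $\mathcal N_0=\mathbb C\Psi$. We prove by induction on $n\ge1$ that
$$\mathbf 1(L(Q)<0)\,\mathcal N_{n-1}=\{0\}\quad\text{for all }Q. \tag{B.1}$$
Assume this for all smaller values of $n$.

For points $z_1,\dots,z_n$ and $I\subset\{1,\dots,n\}$, put
$$\omega_I=\sum_{j\in I}\omega_j,\quad L_I=L\Big(P-\sum_{j\in I}\xi_j\Big),\quad h_I=\prod_{j\in I}h(z_j),\quad a_I=\prod_{j\in I}a(z_j).$$
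Define recursively
$$\Psi_\emptyset=\Psi,\qquad S_I=\sum_{j\in I}\Psi_{I\setminus j},\qquad\Psi_I=(L_I+\omega_I)^{-1}S_I\quad(1\le|I|<n).$$
By the induction hypothesis, each resolvent acts on a vector on which $L_I\ge0$. Hence $\Psi_I\in\mathcal N_{|I|}$ and $\|\Psi_I\|\le\prod_{j\in I}\omega_j^{-1}$.

The operator $L_I+\omega_I$ is injective for almost all values of the variables. Repeated use of (A.1) therefore gives, almost everywhere,
$$a_I\Psi=(-1)^{|I|}h_I\Psi_I\quad(|I|<n),\qquad(L_I+\omega_I)a_I\Psi=(-1)^nh_IS_I\quad(|I|=n). \tag{B.2}$$

Now take $I=\{1,\dots,n\}$. The norms $\|H_f^{1/2}\Psi_{I\setminus n}\|$ are locally bounded, so $a_I\Psi$ is locally square integrable. Since $h_I$ never vanishes, for almost every $(\xi_j)$ the function $(L_I+\omega_I)^{-1}S_I$ is locally square integrable in $\boldsymbol\omega=(\omega_j)\in(0,\infty)^n$. Fix such $(\xi_j)$.

Write each resolvent in $S_I$ as a Laplace integral. This gives
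$$S_I(\boldsymbol\omega)=\int_{\Sigma}e^{-\boldsymbol\omega\cdot\tau}G(\tau)\,d\tau,\qquad\Sigma=\{\tau\in\mathbb R^n:\min_j\tau_j=0\},$$
with $(n-1)$-dimensional measure on $\Sigma$. In the sector $\tau_1>\dots>\tau_n=0$,
$$G(\tau)=e^{-(\tau_{n-1}-\tau_n)L_{\{1,\dots,n-1\}}}\cdots e^{-(\tau_1-\tau_2)L_{\{1\}}}\Psi .$$
The other sectors are obtained by permuting the indices. By the induction hypothesis, $\|G(\tau)\|\le1$.

Diagonalize $L_I$ as multiplication by a variable $x$ in a direct integral. By Fubini's theorem, for almost every $x$ with respect to the spectral measure, two things hold. The integral of $e^{-\boldsymbol\omega\cdot\tau}G(\tau)(x)$ converges absolutely for all $\boldsymbol\omega\in(0,\infty)^n$. The function $\|S_I(\boldsymbol\omega)(x)\|^2(x+\omega_I)^{-2}$ is locally integrable in $\boldsymbol\omega$.

If $x<0$, the continuous function $S_I(\cdot)(x)$ must therefore vanish on the open simplex $\omega_I=-x$. On this simplex,
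$$\boldsymbol\omega\cdot\tau=-x\tau_n+\sum_{j<n}\omega_j(\tau_j-\tau_n).$$
The map $\tau\mapsto(\tau_j-\tau_n)_{j<n}$ is a measure preserving bijection from $\Sigma$ to $\mathbb R^{n-1}$. So the two-sided Laplace transform of $e^{x\tau_n}G(\tau)(x)$ vanishes on an open set. It follows that $G(\tau)(x)=0$ for almost every $\tau$.

Thus $f(L_I)G(\tau)=0$ for all $f\in C_c((-\infty,0))$, for almost all $\tau$ and $(\xi_j)$. By continuity this holds for all of them. The operators $e^{-tL(Q)}$, $t>0$, span a strongly dense subspace of the bounded Borel functions of $L(Q)$. This proves (B.1).

Let $\mathcal N$ be the closure of $\bigcup_m\mathcal N_m$. It reduces every $K(Q)$. By (B.1) with $Q=0$, we have $\Psi_0\in\mathcal N^\perp$. By (B.2), for all $f\in\mathfrak h$ and all $m$,
$$a(f)^m\Psi\in\mathcal N,\qquad\|a(f)^m\Psi\|\le(\|f\|\,\|h/\omega\|)^m .$$
The same recursion applied to $\Psi_0$, with $E=0$ and $P=0$, gives $a(f)^m\Psi_0\in\mathcal N^\perp$ with the same bound.

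Expanding the Weyl operator in normal order, we find $\langle\Psi_0,e^{a^*(f)-a(f)}\Psi\rangle=0$ for all $f$. The Weyl operators act irreducibly on $\mathcal F$, so $\Psi=0$. This is a contradiction. ∎
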